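\documentclass[reqno,a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\bA}{\mathbf A}
\newcommand{\En}{\mathcal E}
\newcommand{\jy}{\langle y\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\title{Semiclassical limit of quantum dynamics with self-consistent
electromagnetic fields: the Vlasov--Maxwell system from the
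Schr\"odinger, Pauli and Dirac equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

This paper derives the Vlasov--Maxwell system from quantum mechanics, for point charges that move in the electromagnetic field they generate. For the Schr\"odinger and Pauli equations we treat mixed states of finite energy and of any size, globally in time. The limit is a weak solution of the kind constructed by DiPerna and Lions \cite{dl}. For the Dirac equation we treat smooth data of any size. We obtain the relativistic system, with an error of the order of Planck's constant $\e$, for as long as the classical solution exists. No cut-off or smearing of the charge is used.

Our starting point is the work of Ambrosio, Figalli, Friesecke, Giannoulis and Paul \cite{affgp}, continued in \cite{flp}. There the potential is prescribed, and its gradient is $BV$ away from repulsive Coulomb singularities. Classical dynamics is shown to emerge for ensembles of wavefunctions whose averaged projector $\g$ obeys, in dimension three,
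\begin{equation}\label{op}
0\le\g\le C_0\,\e^3\,{\rm Id}.
\end{equation}
Forces created by the particles are not treated in \cite{affgp}. For these forces roughness cannot be assumed away, since the information available on them comes from the conservation laws. In electrodynamics this information is $E,B\in L^2$, a full derivative below $BV$. We show that \eqref{op} is still enough.

Let $\g(t)$ act on $L^2(\R^3;\C^2)$, let $\sigma$ be the vector of Pauli matrices, and put $D_A=-i\e\n-A$. In the Coulomb gauge the quantum system is
\begin{equation}\label{MP}
\begin{cases}
i\e\p_t\g=[H,\g],\qquad H=\tfrac12D_A^2-\tfrac{\kappa\e}2\,\sigma\cdot B+\phi,\\[2pt]
-\Delta\phi=\rho,\qquad \p_t^2A-\Delta A=\mathbb PJ,\qquad\dv A=0.
\end{cases}
\end{equation}
Here $E=-\p_tA-\n\phi$, $B=\curl A$, $\mathbb P$ is the projection on divergence-free fields, and
$$
\rho=\tr\g(x,x),\qquad j={\rm Re}\tr(D_0\g)(x,x),\qquad
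J=j-\rho A+\tfrac{\kappa\e}2\curl\tr\bigl(\sigma\g(x,x)\bigr).
$$
The value $\kappa=0$ gives the Maxwell--Schr\"odinger system, and $\kappa=1$ the Maxwell--Pauli system. The expected limit is a Hermitian matrix $f(t,x,v)\ge0$ that solves
\begin{equation}\label{VM}
\begin{cases}
\p_tf+v\cdot\n_xf+(E+v\times B)\cdot\n_vf=\tfrac{i\kappa}2[\sigma\cdot B,f],\\[2pt]
\p_tE-\curl B=-\int v\tr f\,dv,\qquad \dv E=\int\tr f\,dv,\\[2pt]
\p_tB+\curl E=0,\qquad\dv B=0.
\end{cases}
\end{equation}
Thus $\tr f$ solves the usual Vlasov--Maxwell system, and the traceless part of $f$ describes the precession of the spin. The relativistic counterpart of \eqref{MP} is the Dirac--Maxwell system for $\g(t)$ on $L^2(\R^3;\C^4)$,
\begin{equation}\label{DM}
\begin{cases}
i\e\p_t\g=[\alpha\cdot D_A+\beta+\phi,\g],\\[2pt]
\Box\phi=\tr\g(x,x),\qquad\Box A=\tr\bigl(\alpha\g(x,x)\bigr),\qquad\p_t\phi+\dv A=0,
\end{cases}
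\end{equation}
where $\alpha_1,\alpha_2,\alpha_3,\beta$ are the Dirac matrices and $\Box=\p_t^2-\Delta$. Our results, stated precisely in Section~\ref{smain}, are the following.

\smallskip
\noindent(a) Every family of finite energy solutions of \eqref{MP} with bounded mass and energy, satisfying \eqref{op}, has a subsequence whose Wigner transforms and fields converge, at all times $t\ge0$, to a weak solution of \eqref{VM} (Theorem~\ref{tweak}). Such families exist for every bounded classical datum of finite mass and energy.

\smallskip
\noindent(b) If the initial data converge strongly and \eqref{VM} has a classical solution on $[0,T]$, then the whole family converges strongly in $L^2$ on $[0,T]$ (Theorem~\ref{tstrong}).

\smallskip
\noindent(c) Given a smooth solution of the relativistic Vlasov--Maxwell system on $[0,T]$, the solutions of \eqref{DM} with correspondingly prepared data exist on $[0,T]$ for small $\e$, and they converge to it in $L^2$ with rate $\e$ (Theorem~\ref{tdirac}).

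\smallskip
Existence up to time $T$ is part of statement (c), since the energy of \eqref{DM} has no sign. According to the recent preprint \cite{oai}, smooth solutions of the one-species relativistic system with compactly supported particle density are global. Granting that result, which our proofs do not use, $T$ is arbitrary in (c).

For the electrostatic interaction alone, the analogue of (a) was proved in 1993 by Lions and Paul \cite{lp} and by Markowich and Mauser \cite{mm}. Strong convergence for smooth data is due to Lafleche and Saffirio \cite{ls}. A prescribed magnetic field was added in \cite{moller} and \cite{chongyou}. With a self-consistent Maxwell field, the closest results we know are those of Leopold and Saffirio \cite{leosaf}, who smear the charges with a fixed profile, and of Ben Porat \cite{benporat}, who treats point charges with small monokinetic data. The latter paper, of October 2026, describes the derivation of Vlasov--Maxwell from Maxwell--Schr\"odinger as an open problem. For the Dirac equation, the limit in prescribed fields is studied in \cite{gmmp} and \cite{spohn}, and self-consistent WKB solutions of small amplitude in \cite{sm}. To our knowledge (a), (b) and (c) are new.

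Let us describe the proof of (a). In the electrostatic case the force is compact, by elliptic regularity. Here the fields converge only weakly, so the compactness must come from the particles. In \cite{dl} it comes from velocity averaging \cite{glps}, and the argument uses $f\in L^\infty$. Wigner transforms are not uniformly bounded. The Husimi transforms used in \cite{affgp} are bounded, but they erase the high frequencies which interact with an $L^2$ field. Moreover the Wigner equation contains the transport term $A\cdot\n_x$, with $A$ only in $\dot H^1$.

We work with the rescaled kernel $G(x,y)=\g(x+\frac\e2y,x-\frac\e2y)$. Factorizing the magnetic Laplacian turns \eqref{MP} into a conservation law for $G$, whose source consists of products of two $L^2$ functions. The bound \eqref{op} and the Lieb--Thirring inequality put $G$ in $L^{8/3}$, and make $b\mapsto b(x\pm\frac\e2y)G$ bounded from $L^5$ to $L^2$. Since $5$ is below the Sobolev exponent $6$, a smooth change of phase removes the transport term up to a full derivative with a small coefficient. This is the limiting case of velocity averaging identified by Perthame and Souganidis \cite{ps}, and it yields strong compactness of $G$. Averaging lemmas were applied to the Wigner equation with a prescribed scalar potential by Golse and M\"oller \cite{gm}.

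For (c) we combine an approximate solution with a stability estimate, a scheme familiar from nonlinear geometric optics \cite{gues}. The obstacle is that a perturbation of $A$ couples positive and negative energies with strength $1/\e$. An explicit corrector cancels this coupling.

The results have the following limits. As in \cite{lp}, condition \eqref{op} excludes a single pure state of unit mass. We do not remove the subsequence in (a) when no classical solution is available. In (c) the data are prepared to first order in $\e$, and no Dirac sea is present.

\section{Notation and preliminary results}

Throughout, $0<\e\le1$. We write $\tr$ for the trace of a matrix and $\Tr$ for the trace of an operator. Matrices carry the Hilbert--Schmidt norm, and $\jy=(1+|y|^2)^{1/2}$. The space $\dot H^1$ is regarded as a subspace of $L^6(\R^3)$. For a function $b$ on $\R^3$ we set
$$
b_\pm(x,y)=b(x\pm\tfrac\e2y),\qquad\bar b=\tfrac12(b_++b_-),\qquad\delta b=\e^{-1}(b_+-b_-).
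$$
The rescaled kernel and the Wigner transform of an operator $\g$ are
$$
G(x,y)=\g(x+\tfrac\e2y,x-\tfrac\e2y),\qquad
W_\e\g(x,p)=\frac1{(2\pi)^3}\int G(x,y)e^{-ip\cdot y}\,dy,
$$
so that $\|G\|_2=(2\pi)^{3/2}\|W_\e\g\|_2=\e^{-3/2}\|\g\|_{HS}$. We denote by $\Op(w)$ the operator whose Wigner transform is $w$. Let $\mathcal G_\e(z)=(\pi\e)^{-3}e^{-|z|^2/\e}$ on $\R^6$. The coherent state formulas of \cite{lp} show that \eqref{op} implies $0\le W_\e\g*\mathcal G_\e\le(2\pi)^{-3}C_0$, and that
\begin{equation}\label{toep}
0\le\Op(w*\mathcal G_\e)\le(2\pi\e)^3\|w\|_\infty\qquad\text{if }w\ge0.
\end{equation}
We use two inequalities, valid for $\g$ as in \eqref{op} and any $A\in L^2_{\rm loc}$:
\begin{equation}\label{LT}
\int\rho^{5/3}dx\le C\Tr D_A^2\g,\qquad\e^2\|\rho\|_3\le C\Tr D_A^2\g.
\end{equation}
The first is the Lieb--Thirring inequality with magnetic field \cite[Chapter~4]{liebs}. The second follows from the diamagnetic and Sobolev inequalities.

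\begin{lemma}[Moments]\label{lmom}
Let $\g^\e$ satisfy \eqref{op}, let $\Tr(1+D_0^2)\g^\e$ be bounded, and let $W_\e\g^\e\wto g$ in $L^2$ as $\e\to0$. Then $0\le g\le(2\pi)^{-3}C_0$ and
$$
\rho^\e\wto\int\tr g\,dp\ \text{ in }L^{5/3},\qquad
j^\e\wto\int p\tr g\,dp\ \text{ in }L^{5/4},\qquad
\iint|p|^2\tr g\le\liminf_{\e\to0}\Tr D_0^2\g^\e.
$$
\end{lemma}
\begin{proof}
The nonnegative matrices $W_\e\g^\e*\mathcal G_\e$ also converge weakly to $g$. The moments of order $0$ and $1$ in $p$ of their traces are Gaussian mollifications of $\rho^\e$ and $j^\e$. The total moment of order $2$ is $\Tr D_0^2\g^\e+O(\e)$. This gives the bounds on $g$, and the convergence of $\rho^\e,j^\e$ as distributions. Finally $\rho^\e$ is bounded in $L^{5/3}$ by \eqref{LT}, and $|j^\e|^2$ is at most $\rho^\e$ times a function bounded in $L^1$.
\end{proof}

The next lemma is velocity averaging written in the variable $y$. Its proof is the usual splitting of \cite{glps,dl,ps}.

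\begin{lemma}[Averaging]\label{lav}
Let $\psi(y)=\int\varphi(v)e^{-iv\cdot y}dv$ with $\varphi\in C_c^\infty(\R^3)$. Let $\Gamma(t,x,y)\in L^2(\R^7)$ solve
$$
\p_t\Gamma-i\n_x\cdot\n_y\Gamma=\n_x\cdot k+q,\qquad\jy^{-1}k\in L^2,\quad\jy^{-3}q\in L^1.
$$
For all $\theta\in(0,1)$ and $L\ge1$ we can write $\int\Gamma\psi\,dy=R_0+R_1+R_2$, where
\begin{gather*}
\|R_0\|_{H^1(\R^4)}\le C_\psi L\|\Gamma\|_2,\qquad
\|R_1\|_2\le C_\psi\theta^{1/2}\|\Gamma\|_2+C_{\psi,\theta}\|\jy^{-1}k\|_2,\\
\|R_2\|_1\le C_{\psi,\theta}L^{-1}\|\jy^{-3}q\|_1.
\end{gather*}
\end{lemma}
\begin{proof}
Let a hat denote the Fourier transform in $(t,x)$, with dual variable $\zeta=(\tau,\xi)$. Then $(i\tau+\xi\cdot\n_y)\hat\Gamma=i\xi\cdot\hat k+\hat q$. Take $\omega\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Put $s=(\tau+v\cdot\xi)/(\theta|\zeta|)$ and
$$
\psi_1(\zeta,y)=\int\varphi(v)\omega(s)e^{-iv\cdot y}dv,\qquad
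\psi_2(\zeta,y)=\int\varphi(v)\frac{1-\omega(s)}{i\theta s}e^{-iv\cdot y}dv.
$$
Since $\psi=\psi_1+|\zeta|^{-1}(i\tau-\xi\cdot\n_y)\psi_2$, we have
\begin{equation}\label{split}
\int\hat\Gamma\psi\,dy=\int\hat\Gamma\psi_1\,dy+\frac{i\xi}{|\zeta|}\cdot\int\hat k\psi_2\,dy+\frac1{|\zeta|}\int\hat q\psi_2\,dy.
\end{equation}
Define $\hat R_0$ as $\omega(|\zeta|/L)$ times the left hand side. Multiply the right hand side by $1-\omega(|\zeta|/L)$, and let the first two terms form $\hat R_1$ and the last one $\hat R_2$.

The set of $v$ in the support of $\varphi$ with $|s|\le2$ has measure at most $C_\psi\theta$, so $\|\psi_1(\zeta,\cdot)\|_2\le C_\psi\theta^{1/2}$. The function $\psi_2$ is homogeneous of degree $0$ and smooth in $\zeta\ne0$, with values in the Schwartz space in $y$. Plancherel's theorem gives the bounds on $R_0$ and $R_1$. A smooth dyadic piece of $|\zeta|^{-1}\psi_2(\zeta,y)$ at $|\zeta|\sim2^l$ is the Fourier transform of a function with $L^1(\R^4)$ norm at most $C_{\psi,\theta}2^{-l}\jy^{-3}$. Summing over $2^l\gtrsim L$ gives the bound on $R_2$.
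\end{proof}

\section{Finite energy solutions of \eqref{MP}}

In this section and the next one, $C$ depends only on $C_0$. The energy of \eqref{MP} is
$$
\En^\e=\tfrac12\Tr\bigl[(D_A^2-\kappa\e\,\sigma\cdot B)\g\bigr]+\tfrac12\int|E|^2+|B|^2\,dx.
$$
Its first term is nonnegative, because $D_A^2-\e\sigma\cdot B=(\sigma\cdot D_A)^2$.

\begin{definition}\label{dsol}
A triple $(\g,A,\p_tA)$ is an \emph{admissible state} if $\g$ satisfies \eqref{op}, $\Tr\g\le C_0$ and $\Tr D_0^2\g<\infty$, the fields $A\in\dot H^1$ and $\p_tA\in L^2$ are divergence-free, and $\En^\e\le C_0$.

A \emph{finite energy solution} is a weakly continuous curve of admissible states, defined for $t\ge0$, that solves \eqref{MP} in the sense of distributions (the first equation being read on kernels) and satisfies
$$
\En^\e(t)\le\En^\e(0),\qquad\Tr\g(t)^2\le\Tr\g(0)^2\qquad\forall t\ge0.
$$
\end{definition}

\subsection{A priori estimates}

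\begin{lemma}\label{lapriori}
Every admissible state satisfies $\e\int|B|\rho\,dx\le C\e^{1/4}$ and
\begin{equation}\label{ap1}
\|\n A\|_2+\|\p_tA\|_2+\|\n\phi\|_2+\Tr D_A^2\g+\Tr D_0^2\g+\|\rho\|_{5/3}\le C.
\end{equation}
Its rescaled kernel $G$ and the flux $U=-i\n_yG-\bar AG$ satisfy
\begin{gather}
\|G\|_2+\|\n_yG\|_2+\|U\|_2+\|G\|_{8/3}\le C,\label{ap2}\\
\|b_\pm G\|_2\le C\min\{\|b\|_5,\|b\|_6\}\qquad\text{for every function $b$ on $\R^3$.}\label{ap3}
\end{gather}
\end{lemma}
\begin{proof}
The energy bounds the three field terms in \eqref{ap1}. Let $K=\Tr D_A^2\g$, which is finite. By \eqref{LT},
$$
\|\rho\|_2\le\|\rho\|_{5/3}^{5/8}\|\rho\|_3^{3/8}\le C\e^{-3/4}K^{3/4}.
$$
Hence $K\le C+\e\int|B|\rho\le C+C\e^{1/4}K^{3/4}$, and so $K\le C$. Also $\Tr D_0^2\g\le2K+2\|A\|_6^2\|\rho\|_{3/2}\le C$. This proves the first two claims.

Next we use $\g^2\le C_0\e^3\g$. It gives
$$
\|\g\|_{HS}+\|D_A\g\|_{HS}+\|D_0\g\|_{HS}\le C\e^{3/2}.
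$$
Since $U$ and $-i\n_yG$ are the rescaled kernels of $\frac12(D_A\g+\g D_A)$ and $\frac12(D_0\g+\g D_0)$, the $L^2$ bounds in \eqref{ap2} follow. Let $\tilde G(x,y)=\g(x,x-\e y)$, which is $G$ composed with a measure preserving shear. The same operator inequality gives
$$
\|\tilde G(x,\cdot)\|_2^2=\e^{-3}\tr\g^2(x,x)\le C_0\rho(x).
$$
Therefore $\|b_+G\|_2^2\le C_0\int|b|^2\rho$, and the same holds for $b_-$ by self-adjointness. This proves \eqref{ap3}. Finally $\|\n_y\tilde G\|_2=\e^{-3/2}\|\g D_0\|_{HS}\le C$, so the H\"older and Sobolev inequalities give
$$
\iint|\tilde G|^{8/3}\le\int\|\tilde G(x,\cdot)\|_2^{5/3}\|\tilde G(x,\cdot)\|_6\,dx
\le C\Bigl(\int\rho^{5/3}\Bigr)^{1/2}\|\n_y\tilde G\|_2\le C.\qedhere
$$
\end{proof}

\subsection{Existence}

Finite energy solutions for a single wavefunction were built in \cite{gns,kieffer}. We include the argument for density matrices.

\begin{proposition}\label{pexist}
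Every admissible state is the initial value of a finite energy solution.
\end{proposition}
\begin{proof}
Fix $\e$ and let $P_n$ be the Fourier projection on $|\xi|\le n$. Replace $H$ by $P_nHP_n$, $\mathbb PJ$ by $P_n\mathbb PJ$, and the data by $(P_n\g P_n,P_nA,P_n\p_tA)$. On band-limited states this is an ordinary differential equation with locally Lipschitz right hand side, with $\g$ in the trace class and $(A,\p_tA)\in\dot H^1\times L^2$. It conserves the spectrum of $\g$. It also conserves $\En^\e$, because $-J$ is the derivative of the first term of $\En^\e$ with respect to $A$. The initial energies converge to $\En^\e(0)$. So the solutions $(\g_n,A_n)$ are global and satisfy \eqref{ap1} uniformly in $n$.

For $\varphi\in C_c^\infty$ the functions $H_n(t)P_n\varphi$ are bounded in $L^2$, and uniformly small outside large balls. By the Arzel\`a--Ascoli and Rellich theorems, along a subsequence and for all $t$,
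$$
\g_n(t)\varphi\wto\g(t)\varphi\ \text{ in }H^1,\qquad
\p_tA_n(t)\wto\p_tA(t)\ \text{ in }L^2,\qquad
A_n(t)\to A(t)\ \text{ in }L^5_{\rm loc}.
$$
With $S=(1-\Delta)^{1/2}$, the operators $S\g_nS$ converge weakly$^*$ in the trace class. The operators $S^{-1}\varphi S^{-1}$ and $S^{-1}\varphi\n S^{-1}$ are compact. Hence $\rho_n$, $j_n$ and the spin density converge as distributions, and so does $J_n$. It follows that $H_nP_n\varphi\wto H\varphi$ in $L^2$. As $\g_n\varphi$ converges strongly in $L^2_{\rm loc}$, all the equations pass to the limit.

The required inequalities are weakly closed. For the kinetic energy, write $\Tr X\g_nX=\sum_l\langle Xe_l,\g_nXe_l\rangle$, where $X$ is $\sigma\cdot D_{A_n}$ or a component of $D_{A_n}$, and $(e_l)\subset C_c^\infty$ is an orthonormal basis. Each term converges, and Fatou's lemma applies.
\end{proof}

\subsection{The conservation law satisfied by the kernel}

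\begin{lemma}\label{leq}
Every finite energy solution satisfies
\begin{equation}\label{kernel}
\p_tG+\n_x\cdot U=Q,\qquad
Q=i\,\delta A\cdot U-i\,\delta\phi\,G+\tfrac{i\kappa}2\bigl(\sigma\cdot B_+\,G-G\,\sigma\cdot B_-\bigr),
\end{equation}
and $\|\jy^{-3}Q(t)\|_{L^1(\R^6)}\le C$. Moreover $\delta A\c\cdot\n_yG=\n_y\cdot(\delta A\,G)$.
\end{lemma}
\begin{proof}
On kernels $\g(x_1,x_2)$, left and right multiplication by $D_A$ act as $\pi_1=-i\e\n_1-A(x_1)$ and $\pi_2=i\e\n_2-A(x_2)$. They act on different variables, so $\pi_1\cdot\pi_2\g=\pi_2\cdot\pi_1\g$ as distributions. Thus
$$
\frac1{2\e}(\pi_1^2-\pi_2^2)\g=\frac{\pi_1-\pi_2}\e\cdot\frac{\pi_1+\pi_2}2\,\g=(-i\n_x-\delta A)\cdot U,
$$
which gives \eqref{kernel}. For each $y$ we have $\|\delta b(\cdot,y)\|_2\le|y|\|\n b\|_2$. The bound on $Q$ then follows from \eqref{ap1}, \eqref{ap2} and $\jy^{-2}\in L^2(\R^3)$. The last identity holds because $\n_y\cdot\delta A=\overline{\dv A}=0$.
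\end{proof}

\section{Strong compactness of the kernels}

\begin{theorem}[Compactness]\label{tcomp}
Let $(\g^\e,A^\e)$ be finite energy solutions, with $\e\to0$ along a sequence. Assume that $A^\e\to A$ in $C([0,T];L^5_{\rm loc})$ for all $T$. Then $(G^\e)$ is relatively compact in $L^2_{\rm loc}((0,\infty)\times\R^6)$. If $G^\e\to G$ in this space, then also $\bar A^\e G^\e\to AG$ in it.
\end{theorem}
\begin{proof}
Fix $\chi\in C_c^\infty((0,T)\times B_r)$ with $0\le\chi\le1$, where $B_r$ is a ball of $\R^3$. Constants may now depend on $T$ and $r$.

\smallskip\noindent{\bf Step 1: the transport term is almost smooth.}
For a real field $a\in C_c^\infty(\R^4;\R^3)$ we claim that
\begin{equation}\label{small}
\limsup_{\e\to0}\bigl\|\jy^{-1}\chi\,(\bar A^\e-a)G^\e\bigr\|_2\le C\|A-a\|_{L^2(0,T;L^5(B_{r+1}))}.
\end{equation}
Write $A^\e_\pm-a=(A^\e-a)_\pm+(a_\pm-a)$. The last term is $O(\e|y|)$, and is negligible. Where $|y|>1/\e$ the weight is below $\e$, and we use \eqref{ap3} with the $L^6$ norm. Where $|y|\le1/\e$ the points $x\pm\frac\e2y$ lie in $B_{r+1}$, and we use \eqref{ap3} with the $L^5$ norm of the restriction of $A^\e-a$ to this ball. This proves \eqref{small}, whose right hand side can be made as small as we wish.

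\smallskip\noindent{\bf Step 2: change of phase.}
Let $m=\chi e^{-iy\cdot a(t,x)}$ and $\Gamma^\e=mG^\e$. Then
\begin{equation}\label{dy}
-i\n_y\Gamma^\e=mU^\e+k^\e,\qquad k^\e=m(\bar A^\e-a)G^\e,
\end{equation}
and \eqref{kernel} becomes
$$
\p_t\Gamma^\e-i\n_x\cdot\n_y\Gamma^\e=\n_x\cdot k^\e+q^\e,\qquad
q^\e=mQ^\e+\p_tm\,G^\e+\n_xm\cdot U^\e.
$$
Here $\|\Gamma^\e\|_2\le C$ independently of $a$, while $\|\jy^{-3}q^\e\|_1\le C_{\chi,a}$. The norm $\|\jy^{-1}k^\e\|_2$ is controlled by \eqref{small}, and we only consider $a$ and $\e$ for which it is at most $1$.

\smallskip\noindent{\bf Step 3: averaging.}
Fix $R,\eta>0$ and let $\Omega=(0,T)\times B_r\times B_R$. The embedding $H^1(B_R)\subset L^2(B_R)$ is compact, and the functions $\psi$ of Lemma~\ref{lav} are dense in $L^2(\R^3)$. So there are finitely many such $\psi_l$, and $e_l\in L^2(B_R)$, with
$$
\Bigl\|u-\sum_le_l\int u\psi_l\,dy\Bigr\|_{L^2(B_R)}\le\eta\bigl(\|u\|_{L^2(\R^3)}+\|\n u\|_{L^2(B_R)}\bigr)\qquad\forall u.
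$$
By \eqref{dy}, $\Gamma^\e$ is therefore within $C_R\eta$ of $\sum_le_l\int\Gamma^\e\psi_l\,dy$ in $L^1(\Omega)$, with $C_R$ independent of $a$.

Apply Lemma~\ref{lav} to each $\psi_l$. Choose first $\theta$ small, then $a$ so that the right hand side of \eqref{small} is small, and then $L$ large. For small $\e$, the terms $R_1$ and $R_2$ then contribute at most $\eta$ in $L^1(\Omega)$. The terms $R_0$ range in a compact subset of $L^1((0,T)\times B_r)$. Hence $\Gamma^\e$ lies within $(C_R+1)\eta$ of a fixed compact subset of $L^1(\Omega)$.

Multiplication by $e^{iy\cdot a}$ is an isometry, so the same is true of $\chi G^\e$. Since $\eta$ is arbitrary, $(\chi G^\e)$ is relatively compact in $L^1(\Omega)$. The $L^{8/3}$ bound in \eqref{ap2} improves this to $L^2(\Omega)$.

\smallskip\noindent{\bf Step 4: the product.}
Write
$$
\bar A^\e G^\e-AG=(\bar A^\e-a)G^\e+a(G^\e-G)-(A-a)G.
$$
Since $\bar A^\e\to A$ in $L^2_{\rm loc}$, the first term converges to $(A-a)G$ as a distribution. Thus \eqref{small} bounds the first and the third term, and the second tends to $0$. Now let $a$ approach $A$.
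\end{proof}

\section{Weak-strong uniqueness for the limit system}

A \emph{weak solution} of \eqref{VM} is a distributional solution such that $f\ge0$ is bounded, $(f,E,B)$ is weakly continuous in time with values in $L^2$, and the mass $\iint\tr f$ and the energy
$$
\En=\tfrac12\iint|v|^2\tr f\,dx\,dv+\tfrac12\int|E|^2+|B|^2\,dx
$$
are bounded in time. We call it \emph{classical} on $[0,T]$ if $f\in C^1_c([0,T]\times\R^6)$ and $(E,B)\in C([0,T];H^3)\cap C^1([0,T];H^2)$. Classical solutions conserve $\En$ and $\|f\|_2$; for their local existence see \cite{wollman}. As in \cite{ls}, the comparison below differentiates only one of the two solutions.

\begin{proposition}\label{pws}
Let $(f,E,B)$ be a weak solution with $\En(t)\le\En(0)$ and $\|f(t)\|_2\le\|f(0)\|_2$ on $[0,T]$. Let $(f_*,E_*,B_*)$ be a classical solution on $[0,T]$ with the same initial data. Then the two coincide on $[0,T]$.
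\end{proposition}
\begin{proof}
Write $F=(E,B)$, $\tilde F=F-F_*=(\tilde E,\tilde B)$ and $n=\tr f$. Testing the equation for $f$ with $f_*$ gives
$$
\frac d{dt}\iint\tr(ff_*)=\iint\tr\Bigl(f\,\bigl((\tilde E+v\times\tilde B)\cdot\n_vf_*-\tfrac{i\kappa}2[\sigma\cdot\tilde B,f_*]\bigr)\Bigr).
$$
The right hand side vanishes if the factor $f$ is replaced by $f_*$. Together with $\|f(t)\|_2\le\|f_*(t)\|_2=\|f(0)\|_2$, this yields
\begin{equation}\label{ws1}
\|f-f_*\|_2^2(t)\le C\int_0^t\|\tilde F\|_2\|f-f_*\|_2\,ds.
\end{equation}

Let $M=\|E_*\|_\infty$, and let $R\ge1$ bound $|v|$ on the support of $f_*$. Take $\lambda$ smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Set
$$
\chi(t,v)=\tfrac12|v|^2\lambda(|v|-R-Mt),\qquad\vartheta=\tfrac12|v|^2-\chi.
$$
Then $\vartheta$ is radial with compact support in $v$, $\chi$ vanishes on the support of $f_*$, and $\p_t\chi+E_*\cdot\n_v\chi\le2M\chi$. Consider
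$$
Y=\tfrac12\|\tilde F\|_2^2+\iint\chi n=\En+\Phi,\qquad
\Phi=\tfrac12\|F_*\|_2^2-\int F\cdot F_*-\iint\vartheta n.
$$
Test the Maxwell equations with $F_*$ and the Vlasov equation with $\vartheta$; a cut-off in $x$ is removed using $n\in L^1\cap L^2$. With $J=\int vn\,dv$ and $J_*=\int\n_v\vartheta\,n_*\,dv$ we get
\begin{align*}
\Phi'&=\int J_*\cdot\tilde E+\int J\cdot E_*-\iint(\p_t\vartheta+E\cdot\n_v\vartheta)n\\
&=-\iint\tilde E\cdot\n_v\vartheta\,(n-n_*)+\iint(\p_t\chi+E_*\cdot\n_v\chi)n.
\end{align*}
Since $Y(0)=0$ and $\En(t)\le\En(0)$, we obtain
$$
Y(t)\le C\int_0^t\bigl(\|\tilde F\|_2\|f-f_*\|_2+Y\bigr)ds.
$$
Add \eqref{ws1} and apply Gronwall's lemma.
\end{proof}

\section{Approximate solutions of the Dirac--Maxwell system}\label{sdirac}

Let $h(v)=\alpha\cdot v+\beta$ and $\hat v=v/\langle v\rangle$. The eigenvalues of $h(v)$ are $\pm\langle v\rangle$, and $\Pi(v)=\frac12(1+h(v)/\langle v\rangle)$ projects on the positive eigenspace. A matrix $u$ has a diagonal part
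$$
\mathsf Pu=\Pi u\Pi+(1-\Pi)u(1-\Pi)
$$
and an off-diagonal part $u-\mathsf Pu$. The map $u\mapsto i[h,u]$ vanishes on diagonal matrices and is invertible on off-diagonal ones.

In this section $(f,E,B)$ is a fixed solution, with scalar $f\ge0$, of the relativistic system
\begin{equation}\label{RVM}
\begin{cases}
\p_tf+\hat v\cdot\n_xf+(E+\hat v\times B)\cdot\n_vf=0,\\[2pt]
\p_tE-\curl B=-\int\hat vf\,dv,\quad\dv E=\int f\,dv,\quad\p_tB+\curl E=0,\quad\dv B=0.
\end{cases}
\end{equation}
We assume that $f\in C_c^\infty([0,T]\times\R^6)$ and $(E,B)\in C^\infty([0,T];H^m)$ for all $m$. Constants may depend on this solution, but not on $\e$. Its Lorenz potential $\bA_0=(\phi_0,A_0)$ solves $\Box\bA_0=\int(1,\hat v)f\,dv$, with initial data
$$
\phi_0=(-\Delta)^{-1}\!\int f\,dv,\quad\p_t\phi_0=0,\quad A_0=\curl(-\Delta)^{-1}B,\quad\p_tA_0=-E-\n\phi_0.
$$
It is bounded together with all its derivatives.

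\subsection{Norms}

Let $\Lambda=1-\e^2\Delta$. For functions $b$, operators $\g$ and potentials $\mathbf a=(\varphi,a)$ with values in $\dot H^1$, put
$$
\|b\|_\e=\|\Lambda b\|_2,\qquad
\|\g\|_*=\e^{-3/2}\|\Lambda\g\Lambda\|_{HS},\qquad
\mathcal N(\mathbf a)=\|\n_{t,x}\mathbf a\|_\e+\|a\|_2.
$$
We write $O_{\mathcal S}(\e^k)$ for $\e^k$ times a symbol that is bounded in the Schwartz space, uniformly in $t$ and $\e$.

\begin{lemma}\label{lnorm}
For every $\g$, every $b\in\dot H^1$ and every $w=O_{\mathcal S}(1)$,
\begin{gather}
\|\g(x,x)\|_\e\le C\|\g\|_*,\label{n1}\\
\|b\g\|_*+\|\g b\|_*\le C\e^{-1/2}\|\n b\|_\e\|\g\|_*,\label{n2}\\
\|\Op(w)\|_*\le C,\qquad\|b\Op(w)\|_*\le C\|b\|_\e,\qquad\|[b,\Op(w)]\|_*\le C\e\|\n b\|_\e.\label{n3}
\end{gather}
The bound on the commutator is for scalar $b$, and the bound on $b\Op(w)$ holds for all $b\in H^2$.
\end{lemma}
\begin{proof}
The Fourier transform of $\g(x,x)$ is a multiple of $\int\hat\g(\xi-\eta,\eta)\,d\eta$. As a function of $\eta$, the weight
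$$
\frac{\langle\e\xi\rangle^2}{\langle\e(\xi-\eta)\rangle^2\langle\e\eta\rangle^2}\le C\bigl(\langle\e\eta\rangle^{-2}+\langle\e(\xi-\eta)\rangle^{-2}\bigr)
$$
has $L^2$ norm at most $C\e^{-3/2}$. The Cauchy--Schwarz inequality gives \eqref{n1}.

For \eqref{n2}, write $\Lambda(bu)=b\Lambda u-2\e^2\n b\cdot\n u-\e^2u\Delta b$. Use $\|u\|_\infty\le C\e^{-3/2}\|u\|_\e$, also with $\n b$ in place of $u$, and
$$
\|b\|_\infty\le C\|\n b\|_2^{1/2}\|\n^2b\|_2^{1/2}\le C\e^{-1/2}\|\n b\|_\e.
$$
This bounds the operator norm of $\Lambda b\Lambda^{-1}$ by $C\e^{-1/2}\|\n b\|_\e$.

Finally, $\|\g\|_*$ is the $L^2$ norm of $(1-\n_+^2)(1-\n_-^2)G$, where $\n_\pm=\frac\e2\n_x\pm\n_y$. The three rescaled kernels in \eqref{n3} are $G$, $b_+G$ and $\e\,\delta b\,G$, with $G$ a Schwartz function. Since $\n_\pm b_\pm=\e(\n b)_\pm$ and $\n_\mp b_\pm=0$, at most two derivatives fall on $b$. Together with $\|\delta b(\cdot,y)\|_2\le|y|\|\n b\|_2$, this gives \eqref{n3}.
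\end{proof}

\subsection{The expansion}

Let $\bA=(\phi,A)$ be a potential that is bounded with all its derivatives. Let $H_{\bA}=\alpha\cdot D_A+\beta+\phi$ and $w(t,x,p)=u(t,x,p-A(t,x))$, with $u$ smooth and compactly supported. If $G$ is the rescaled kernel of $\g=\Op(w)$, those of $H_{\bA}\g$ and $\g H_{\bA}$ are
$$
\bigl(\alpha\cdot(-i\n_y-\tfrac{i\e}2\n_x-A_+)+\beta+\phi_+\bigr)G,\qquad
(-i\n_y+\tfrac{i\e}2\n_x-A_-)G\cdot\alpha+G(\beta+\phi_-).
$$
Expand $\bA_\pm$ to second order in $\e y$. The Wigner transform of $\p_t\g+\frac i\e[H_{\bA},\g]$, written in the variable $v=p-A$, is then
\begin{equation}\label{moyal}
\frac i\e[h,u]+\mathcal Lu+\mathcal M_{\bA}u+\e\mathcal R_Au+O_{\mathcal S}(\e^2).
\end{equation}
Here $\{\cdot,\cdot\}$ is the anticommutator, repeated indices are summed, and
\begin{gather*}
\mathcal Lu=\p_tu+\tfrac12\{\alpha_j,\p_{x_j}u\},\qquad
\mathcal R_Au=\tfrac i8\,\p_k\p_lA_j\,[\alpha_j,\p_{v_k}\p_{v_l}u],\\
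\mathcal M_{\bA}u=-(\p_tA+\n\phi)\cdot\n_vu+\tfrac12(\p_kA_j-\p_jA_k)\{\alpha_j,\p_{v_k}u\}.
\end{gather*}
These operators preserve Hermitian matrices, and $\mathcal M_{\bA}$ is linear in $\bA$. Put
$$
\mathcal L_0=\mathcal L+\mathcal M_{\bA_0},\qquad u_0=\tfrac12f\,\Pi.
$$

\begin{lemma}\label{lsolv}
We have $[h,u_0]=0$, $\int(\tr u_0,\tr\alpha u_0)\,dv=\int(1,\hat v)f\,dv$ and $\mathsf P\mathcal L_0u_0=0$.
\end{lemma}
\begin{proof}
The anticommutation relations give $\frac12\{\alpha_j,\Pi\}=\frac12(\alpha_j+\hat v_j)$, whose diagonal part is $\hat v_j\Pi$. This settles the second claim, and the first is clear. Let $\mathcal D_j=\p_{x_j}+(\p_kA_{0,j}-\p_jA_{0,k})\p_{v_k}$. Then $\mathcal D_j\hat v_j=0$, because $\p_{v_k}\hat v_j$ is symmetric. Hence
$$
2\mathcal L_0u_0=(\p_tf+E\cdot\n_vf)\Pi+f\,E\cdot\n_v\Pi+\tfrac12(\alpha_j+\hat v_j)\mathcal D_jf.
$$
Derivatives of $\Pi$ are off-diagonal, and $\hat v_j\mathcal D_j=\hat v\cdot\n_x+(\hat v\times B)\cdot\n_v$. So the diagonal part is $\Pi$ times the left hand side of the Vlasov equation.
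\end{proof}

Consequently there is a unique off-diagonal $o(t,x,v)$ with
\begin{equation}\label{off}
i[h,o]=-\mathcal L_0u_0.
\end{equation}
It is Hermitian, smooth, and supported in the support of $f$. Its value at $t=0$ depends only on $(f,E,B)(0)$.

\begin{proposition}\label{papp}
Let $d_0\in C_c^\infty(\R^6)$ be Hermitian and diagonal. There are a potential $\bA_a=\bA_0+\e\bA_1$ and an operator $\g_a=\Op(w)$, with
$$
w=(u_0+\e u_1+\e^2u_2)(t,x,p-A_a),
$$
that have the following properties. The $u_l$ belong to $C_c^\infty([0,T]\times\R^6)$, $\n_{t,x}\bA_1\in C^\infty([0,T];H^m)$ for all $m$, and none of these depends on $\e$. At $t=0$,
\begin{equation}\label{init}
u_1=o+d_0,\qquad\bA_1=\Bigl((-\Delta)^{-1}\!\int\tr d_0\,dv,\ 0\Bigr),\qquad\p_t\bA_1=0.
\end{equation}
Finally, on $[0,T]$,
\begin{equation}\label{resid}
\Bigl\|\p_t\g_a+\frac i\e[H_{\bA_a},\g_a]\Bigr\|_*+\bigl\|\Box\bA_a-(\tr\g_a,\tr\alpha\g_a)(x,x)\bigr\|_\e\le C\e^2.
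\end{equation}
\end{proposition}
\begin{proof}
Take $u_1=o+d$ with $d$ diagonal. By Lemma~\ref{lsolv} and \eqref{off}, the terms of order $\e^{-1}$ and $\e^0$ in \eqref{moyal} vanish. The term of order $\e$ is
$$
i[h,u_2]+Z,\qquad Z=\mathcal L_0(o+d)+\mathcal M_{\bA_1}u_0+\mathcal R_{A_0}u_0.
$$
It can be cancelled by a choice of $u_2$ as soon as $\mathsf PZ=0$. We therefore solve the linear system
\begin{equation}\label{lin}
\mathsf P\mathcal L_0d=-\mathsf P\bigl(\mathcal L_0o+\mathcal M_{\bA_1}u_0+\mathcal R_{A_0}u_0\bigr),\qquad
\Box\bA_1=\int\bigl(\tr u_1,\tr\alpha u_1\bigr)dv,
\end{equation}
with the data \eqref{init}.

Write $\mathcal L_0=\p_t+\mathcal A^\mu\p_\mu$, where $\p_\mu$ runs over the derivatives in $(x,v)$. The coefficients $\mathcal A^\mu$ are symmetric for the product $\tr(uu')$ on Hermitian matrices, and $\mathsf P$ is an orthogonal projection. Hence $d\mapsto\p_td+\mathsf P\mathcal A^\mu\p_\mu(\mathsf Pd)$ is a symmetric hyperbolic operator, whose coefficients are bounded with all their derivatives. For diagonal data and source its solution is diagonal, and on such solutions the operator equals $\mathsf P\mathcal L_0$.

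The source in the first equation of \eqref{lin} is supported in the support of $f$. By finite speed of propagation, $d$ is supported in a compact set that does not depend on $\bA_1$. On such functions the couplings $\n_{t,x}\bA_1\mapsto\mathcal M_{\bA_1}u_0$ and $d\mapsto\int(\tr d,\tr\alpha d)\,dv$ are bounded in every $H^m$. Picard iteration thus gives a smooth solution of \eqref{lin} on $[0,T]$.

The first term in \eqref{resid} is now estimated by \eqref{moyal} and \eqref{n3}. Since $\g_a(x,x)=\int w\,dp$, the second term is the norm of $\e^2\int(\tr u_2,\tr\alpha u_2)\,dv$.
\end{proof}

\begin{definition}[Prepared data]\label{dprep}
A family of initial data for \eqref{DM}, with $\g^\e(0)\ge0$ of trace class, is \emph{prepared} for $(f,E,B)$ if it satisfies the constraints $\p_t\phi^\e+\dv A^\e=0$ and $\dv E^\e=\tr\g^\e(x,x)$, and if for some $d_0$ as above we have, at $t=0$,
$$
\bigl\|\g^\e-\Op\bigl((u_0+\e o+\e d_0)(x,p-A_0)\bigr)\bigr\|_*+\mathcal N(\bA^\e-\bA_0-\e\bA_1)=o(\e^{3/2}).
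$$
\end{definition}

Thus the diagonal part of the first order correction is arbitrary, and only the off-diagonal part is prescribed.

\begin{remark}\label{rprep}{\rm
Prepared data satisfying \eqref{op} always exist. At $t=0$ let $w_0=u_0(x,p-A_0)$ and $w_1=(o+d_0)(x,p-A_0)$. Choose $d_0=\chi\,{\rm Id}$, with $\chi\in C_c^\infty$ nonnegative and so large on the support of $f(0)$ that $w_1-\frac14\Delta_{x,p}w_0\ge0$. Set
$$
\g^\e(0)=\Op\Bigl(\bigl(w_0+\e w_1-\tfrac\e4\Delta_{x,p}w_0\bigr)*\mathcal G_\e\Bigr).
$$
This operator obeys \eqref{op} by \eqref{toep}, and its Wigner transform is $w_0+\e w_1+O_{\mathcal S}(\e^2)$. Take $\phi^\e(0)=(-\Delta)^{-1}\tr\g^\e(0,x,x)$, and let the other data for the potential be those of $\bA_0$. The constraints hold, and the error in Definition~\ref{dprep} is $O(\e^2)$.}
\end{remark}

\section{Main convergence results}\label{smain}

\subsection{The Schr\"odinger and Pauli equations}

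\begin{theorem}\label{tweak}
Let $\kappa\in\{0,1\}$. Let $(\g^\e,A^\e)$, $\e\to0$, be finite energy solutions of \eqref{MP}, all with the same $C_0$. There are a subsequence and a weak solution $(f,E,B)$ of \eqref{VM} on $[0,\infty)$ such that, for every $t\ge0$,
$$
W_\e\g^\e(t)\wto f(t,x,p-A(t,x)),\qquad(E^\e,B^\e)(t)\wto(E,B)(t)\qquad\text{in }L^2,
$$
where $A=\curl(-\Delta)^{-1}B$. Moreover $0\le f\le(2\pi)^{-3}C_0$ and
\begin{equation}\label{ineq}
\En(t)\le\liminf_{\e\to0}\En^\e(0),\qquad\|f(t)\|_2\le\liminf_{\e\to0}\|W_\e\g^\e(0)\|_2.
\end{equation}
For every Schwartz function $\varphi$, the averages $\int W_\e\g^\e\varphi(p)\,dp$ converge strongly in $L^2_{\rm loc}((0,\infty)\times\R^3)$.
\end{theorem}
\begin{proof}
{\bf Step 1: extraction.}
We have the bounds of Lemma~\ref{lapriori}. By \eqref{MP} and \eqref{kernel}, $\p_tA^\e$ and $G^\e$ are equicontinuous in time as distributions. Along a subsequence, therefore, $A^\e\to A$ in $C([0,T];L^5_{\rm loc})$ for all $T$, while $\n_{t,x}A^\e(t)$ and $G^\e(t)$ converge weakly in $L^2$ for every $t$. The limits are weakly continuous in time.

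Let $G$ be the limit of $G^\e$, and let $g$ be the limit of $W_\e\g^\e$. Define $f(t,x,v)=g(t,x,v+A(t,x))$. Lemma~\ref{lmom} gives the bounds on $f$, and for every $t$,
$$
\rho^\e\wto\rho:=\int\tr f\,dv\ \text{ in }L^{5/3},\qquad
j^\e-\rho^\e A^\e\wto J:=\int v\tr f\,dv\ \text{ in }L^{5/4}.
$$
In particular $\n\phi^\e(t)\wto\n\phi(t)$ in $L^2$, with $-\Delta\phi=\rho$. By Theorem~\ref{tcomp}, $G^\e\to G$ and $\bar A^\e G^\e\to AG$ strongly in $L^2_{\rm loc}$. Since $G^\e(t)$ is bounded in $L^2$, this also proves the statement on the averages.

\smallskip\noindent{\bf Step 2: the limit of the conservation law.}
Testing against smooth functions and translating in $x$, we see that
$$
\delta A^\e\wto(y\cdot\n)A,\qquad\delta\phi^\e\wto y\cdot\n\phi,\qquad B^\e_\pm\wto B
\qquad\text{in }L^2_{\rm loc}((0,\infty)\times\R^6).
$$
By Lemma~\ref{leq},
$$
\delta A^\e\cdot U^\e=-i\n_y\cdot(\delta A^\e G^\e)-\delta A^\e\cdot(\bar A^\e G^\e).
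$$
So each product in $Q^\e$ has one weakly and one strongly convergent factor. With $U=-i\n_yG-AG\in L^\infty_tL^2$, we obtain
\begin{equation}\label{limG}
\p_tG+\n_x\cdot U=i\,((y\cdot\n)A)\cdot U-i\,(y\cdot\n\phi)G+\tfrac{i\kappa}2[\sigma\cdot B,G].
\end{equation}

\smallskip\noindent{\bf Step 3: the Vlasov equation.}
Let $m=e^{-iy\cdot A}$ and $\Gamma=mG$. Then $\Gamma=\int fe^{iv\cdot y}dv$ and $mU=-i\n_y\Gamma$. We may multiply \eqref{limG} by $m$ and use the Leibniz rule. Indeed $G,U\in L^2_{\rm loc}$, the right hand side is in $L^1_{\rm loc}$, and $A$ can be approximated by smooth fields in $H^1_{\rm loc}(dt\,dx)$ and almost everywhere. Using $(v\times B)_k=v_j(\p_kA_j-\p_jA_k)$ we find
$$
\p_t\Gamma-i\n_x\cdot\n_y\Gamma=iy\cdot\bigl(E\,\Gamma+(-i\n_y\Gamma)\times B\bigr)+\tfrac{i\kappa}2[\sigma\cdot B,\Gamma].
$$
The right hand side is in $\jy^3L^1$, so we can test with Schwartz functions of $y$. After a Fourier transform in $y$, this is the first equation in \eqref{VM}.

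\smallskip\noindent{\bf Step 4: the Maxwell equations.}
The spin current tends to $0$ as a distribution, so $\Box A=\mathbb PJ$. Test the trace of the Vlasov equation with a radial cut-off at $|v|\sim R$. The magnetic term drops out. The electric term is $O(R^{-1/2})$, because
$$
\Bigl\|\int_{R\le|v|\le2R}\tr f\,dv\Bigr\|_2\le CR^{3/2}\Bigl(\iint_{|v|\ge R}\tr f\Bigr)^{1/2}\le CR^{1/2}.
$$
Hence $\p_t\rho+\dv J=0$, which gives $\p_t\n\phi=J-\mathbb PJ$. Therefore $\p_tE-\curl B=-J$. The other three Maxwell equations follow from the definitions of $E$ and $B$.

\smallskip\noindent{\bf Step 5: the inequalities.}
The second inequality in \eqref{ineq} follows from $\|f\|_2=\|g\|_2$ and Definition~\ref{dsol}. For the first, the spin term in $\En^\e$ is $O(\e^{1/4})$, and the field energy is lower semicontinuous. Let $\chi\in C_c^\infty(\R^3)$ with $0\le\chi\le1$. Then
$$
\Tr D_{A^\e}^2\g^\e+C_\chi\e\ge\Tr D_{A^\e}^2\chi\g^\e\chi
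=\Tr D_0^2\chi\g^\e\chi+\int\chi^2\bigl(|A^\e|^2\rho^\e-2A^\e\cdot j^\e\bigr)dx.
$$
The last integral converges, because $A^\e(t)\to A(t)$ in $L^5_{\rm loc}$. Apply Lemma~\ref{lmom} to $\chi\g^\e\chi$, whose Wigner transform tends weakly to $\chi^2g$, and let $\chi\uparrow1$. We get
\begin{equation}\label{lsc}
\iint|v|^2\tr f(t)\le\liminf_{\e\to0}\Tr D_{A^\e}^2\g^\e(t),
\end{equation}
and the first inequality in \eqref{ineq} follows.
\end{proof}

\begin{theorem}\label{tstrong}
In the setting of Theorem~\ref{tweak}, let $(f_*,E_*,B_*)$ be a classical solution of \eqref{VM} on $[0,T]$. Let $\En_*$ be its energy, $A_*=\curl(-\Delta)^{-1}B_*$ and $g_*=f_*(t,x,p-A_*)$. Assume that at $t=0$
\begin{equation}\label{strong0}
W_\e\g^\e\to g_*\ \text{ and }\ (E^\e,B^\e)\wto(E_*,B_*)\ \text{ in }L^2,\qquad\En^\e\to\En_*.
\end{equation}
Then, for the whole family and every $t\in[0,T]$,
$$
\|W_\e\g^\e(t)-g_*(t)\|_2+\|E^\e(t)-E_*(t)\|_2+\|B^\e(t)-B_*(t)\|_2\to0.
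$$
\end{theorem}
\begin{proof}
By \eqref{ineq} and \eqref{strong0}, every limit given by Theorem~\ref{tweak} satisfies the assumptions of Proposition~\ref{pws}. So it equals $(f_*,E_*,B_*)$, and the whole family converges weakly. Since $\limsup\|W_\e\g^\e(t)\|_2\le\|g_*(0)\|_2=\|g_*(t)\|_2$, the Wigner transforms converge strongly. Since $\limsup\En^\e(t)\le\En_*$, inequality \eqref{lsc} gives $\limsup\|(E^\e,B^\e)(t)\|_2\le\|(E_*,B_*)(t)\|_2$. Hence the fields converge strongly too.
\end{proof}

\begin{remark}{\rm
Let $f_0\ge0$ be bounded, with finite mass and kinetic energy. Let $E_0,B_0\in L^2$ satisfy the two divergence constraints in \eqref{VM}. Put $A_0=\curl(-\Delta)^{-1}B_0$ and $g_0=f_0(x,p-A_0)$, and take
$$
\g^\e(0)=\Op(g_0*\mathcal G_\e),\qquad A^\e(0)=A_0,\qquad\p_tA^\e(0)=-\mathbb PE_0.
$$
The density $\int\tr f_0\,dv$ is in $L^1\cap L^{5/3}$, so $\iint|p|^2\tr g_0<\infty$. The functions $\rho^\e$ and $j^\e$ are mollifications of the moments of $g_0$, and $\Tr D_0^2\g^\e=\iint|p|^2\tr g_0+O(\e)$. By \eqref{toep} these states are admissible for some $C_0$, and they satisfy \eqref{strong0}. In view of Proposition~\ref{pexist}, Theorem~\ref{tweak} thus applies to every such datum.}
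\end{remark}

\subsection{The Dirac equation}

\begin{theorem}\label{tdirac}
Let $(f,E,B)$ be a solution of \eqref{RVM} on $[0,T]$ as in Section~\ref{sdirac}, and consider initial data prepared for it. For all small $\e$, the system \eqref{DM} has a unique solution on $[0,T]$ with $\g^\e$ continuous for $\|\cdot\|_*$ and $\n_{t,x}\bA^\e\in C([0,T];H^2)$. For $t\in[0,T]$ it satisfies
$$
\bigl\|W_\e\g^\e(t)-\tfrac12(f\Pi)(t,x,p-A_0(t,x))\bigr\|_2+\|E^\e(t)-E(t)\|_2+\|B^\e(t)-B(t)\|_2\le C\e.
$$
\end{theorem}
\begin{proof}
Let $(\g_a,\bA_a)$ be given by Proposition~\ref{papp}, and write $H_a=H_{\bA_a}$. Since $\|[\Lambda,H_a]\Lambda^{-1}\|\le C\e$, the propagator of $H_a$ is bounded for $\|\cdot\|_\e$ on $[0,T]$, uniformly in $\e$. So the propagator of $\p_t+\frac i\e[H_a,\cdot\,]$ is uniformly bounded for $\|\cdot\|_*$.

Set $\mathbf a=(\varphi,a)=\bA^\e-\bA_a$ and $V=\varphi-\alpha\cdot a$. By \eqref{n1} and \eqref{n2}, the evolution equations in \eqref{DM} form a semilinear system for $(\g^\e,\mathbf a)$, whose nonlinearity is Lipschitz on bounded sets for the norm $\|\g^\e\|_*+\mathcal N(\mathbf a)$. There is thus a unique local solution, which continues as long as this norm stays bounded. The operator $\g^\e(t)$ is unitarily equivalent to $\g^\e(0)$. Conservation of charge and the initial constraints propagate the Lorenz condition.

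\smallskip\noindent{\bf Step 1: the corrector.}
Let $h_a=h(p-A_a)+\phi_a$ be the symbol of $H_a$. Let $w_0=u_0(t,x,p-A_a)$ and $b_j=\p_{p_j}w_0$. Differentiating the identity $[h_a,w_0]=0$ with respect to $p_j$ gives
\begin{equation}\label{cancel}
[\alpha_j,w_0]+[h_a,b_j]=0.
\end{equation}
Define
$$
K=-a_j\Op(b_j),\qquad\eta=\g^\e-\g_a-K.
$$
By \eqref{n3}, $\|K\|_*+\|\p_tK\|_*\le C\mathcal N(\mathbf a)$. The equation for $\eta$ is
\begin{equation}\label{eta}
\p_t\eta+\frac i\e[H_a,\eta]=-\frac i\e\bigl([V,\g_a]+[H_a,K]\bigr)-\p_tK-\frac i\e[V,\g^\e-\g_a]-r,
\end{equation}
where $\|r\|_*\le C\e^2$ by \eqref{resid}. We expand the two singular terms:
\begin{align*}
[V,\g_a]&=[\varphi,\g_a]-[a_j,\g_a]\alpha_j-a_j\Op\bigl([\alpha_j,w_0]+O_{\mathcal S}(\e)\bigr),\\
[H_a,K]&=i\e(\alpha\cdot\n a_j)\Op(b_j)-a_j\Op\bigl([h_a,b_j]+O_{\mathcal S}(\e)\bigr).
\end{align*}
The terms of order $1$ cancel by \eqref{cancel}. All the others are estimated by \eqref{n3}, so that
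$$
\bigl\|[V,\g_a]+[H_a,K]\bigr\|_*\le C\e\,\mathcal N(\mathbf a).
$$

\smallskip\noindent{\bf Step 2: the energy estimate.}
Let $Y=\|\eta\|_*+\mathcal N(\mathbf a)$, so that $\|\g^\e-\g_a\|_*\le CY$. By \eqref{n2}, the nonlinear term in \eqref{eta} has norm at most $C\e^{-3/2}Y^2$. By \eqref{n1} and \eqref{resid}, $\|\Box\mathbf a\|_\e\le C(Y+\e^2)$. Duhamel's formula and the energy estimate for the wave equation give
$$
Y(t)\le CY(0)+C\int_0^t\bigl(Y+\e^{-3/2}Y^2+\e^2\bigr)ds.
$$
For prepared data $Y(0)=o(\e^{3/2})$. As long as $Y\le\e^{3/2}$, Gronwall's lemma gives $Y\le C(Y(0)+\e^2)=o(\e^{3/2})$. By continuity, for small $\e$ the solution exists on $[0,T]$ and $Y\le\e^{3/2}$ there.

Finally, $W_\e\g_a$ and the fields of $\bA_a$ differ by $O(\e)$ in $L^2$ from $u_0(t,x,p-A_0)$ and $(E,B)$. This proves the theorem.
\end{proof}

\end{document}
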